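\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\supp}{supp}

\title{On the Symmetries of Dense Lattices\\ and Their Shortest Vectors}
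\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best lattice packings in low dimensions have very large automorphism groups. We show that this cannot persist in high dimensions. A lattice of rank $n$ with minimum $\lambda$ and covering radius $\mu$ has at most $\exp\big(O((\mu/\lambda)^2\log^5 n)\big)$ automorphisms, which is optimal up to the power of $\log n$. In particular, the densest lattice packings have only quasi-polynomially many symmetries. We deduce that in any lattice, the orbit of a shortest vector has size at most $\exp(n^{1/2+o(1)})$. Finally, we prove the same bound for the kissing number of every Construction~D lattice whose chain of codes is closed under the Schur product. Thus neither a transitive group nor a Schur-closed chain can produce a lattice with exponential kissing number.

\medskip
\noindent\emph{Keywords:} Lattice packing, automorphism group, kissing number, Construction D, reverse Minkowski theorem.

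\noindent\emph{2020 Mathematics Subject Classification:} 11H56, 11H31, 11H71, 20C10.
\end{abstract}

\tableofcontents

\section{Introduction}

In small dimensions, good sphere packings and large finite groups appear together. The lattice $E_8$ has $696729600$ automorphisms, and the Leech lattice has more than $8\cdot 10^{18}$. There is room for such behavior in every dimension, since a lattice of rank $n$ can have $2^n n!$ automorphisms. This paper concerns the question of how symmetric a \emph{dense} lattice can be when $n$ is large.

Three lines of research lead to this question. The first is the search for dense packings. In a lattice with a prescribed automorphism group, short vectors occur in orbits, so an averaging argument can gain a factor as large as the order of the group. Venkatesh \cite{Ven} and Gargava \cite{Gar} improved the Minkowski--Hlawka bound in this way, using groups of order $n^{1+o(1)}$. An exponential gain of this kind would need a dense lattice with a group of exponential order.

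The second is the problem of whether a lattice can have exponentially many shortest vectors. For decades the record belonged to the Barnes--Wall lattices, whose $n^{\Theta(\log n)}$ shortest vectors form a single orbit \cite{CS}. Orthogonal groups have exponentially large orbits with all angles at least $60^\circ$; for example, take the $\pm1$ image of a suitable binary linear code. One may ask whether such an orbit can consist of shortest vectors of a lattice.

The third is the passage from codes to lattices. There are binary linear codes with exponentially many words of minimum weight \cite{ABV}. Vl\u{a}du\c{t} \cite{Vla} proposed to convert them into lattices by Construction~D, but Bennett, Golovnev and Regev \cite{BGR} showed that the argument is invalid, because minimum weight words need not give shortest vectors. If the chain of codes is closed under the Schur product, then the lattice does contain the lift of every codeword \cite{KO}. It is therefore natural to ask whether Schur-closed chains can repair the construction.

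We show that none of these three approaches can succeed. We do not decide whether lattices with exponential kissing number exist at all.

\subsection{Our main results}

Throughout, $n$ is the rank of the lattice, $\ell=\log(2n)$, and $C$ denotes a positive absolute constant that may change from line to line.

\subsubsection{Automorphism groups of dense lattices.}
Our main result, Theorem~\ref{thm:main}, states that every lattice $\Lambda$ with minimum $\lambda$ and covering radius $\mu$ satisfies
\[
\log|\Aut(\Lambda)|\le C\,(\mu/\lambda)^2\,\ell^5 .
\]
The dependence on $\mu/\lambda$ is optimal, and at least one factor $\ell$ is necessary (Remark~\ref{rem:sharp}). The theorem has the following consequences.
\begin{itemize}
\item Every densest lattice packing in dimension $n$ has at most $\exp(C\ell^5)$ automorphisms (Corollary~\ref{cor:densest}).
\item If $\Lambda$ is unimodular, or if its automorphism group is irreducible over $\Q$, then its Hermite invariant $\gamma$ satisfies $\gamma\cdot\log|\Aut(\Lambda)|\le Cn\ell^5$ (Corollary~\ref{cor:semistable}).
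\item Every lattice of packing density $2^{-O(n)}$ has an invariant sublattice of rank at least $(1-\varepsilon)n$ with quasi-polynomially many automorphisms (Corollary~\ref{cor:good}).
\end{itemize}

\subsubsection{Orbits of short vectors.}
With no assumption on density, every non-zero $v\in\Lambda$ satisfies
\[
\log|\Aut(\Lambda)\,v|\le C\,\frac{\|v\|}{\lambda}\,\sqrt n\,\ell^{7/2}
\]
(Theorem~\ref{thm:orbit}). Hence a lattice with exponentially many shortest vectors must have exponentially many orbits of them.

\subsubsection{Lattices from binary codes.}
If a binary linear code has exponentially many words of minimum weight, then the $0/1$ lifts of its codewords generate a non-zero vector of polylogarithmic length (Theorem~\ref{thm:lifts}). Moreover, every Construction~D lattice with a Schur-closed chain has kissing number at most $\exp(C\sqrt n\,\ell^{11/2})$ (Theorem~\ref{thm:D}).

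\subsection{Previous work on symmetries of lattices}

For large $n$, the maximal order of a finite subgroup of $\GL_n(\Q)$ is $2^nn!$; see Friedland \cite{Fri}. At the other extreme, Bannai \cite{Ban} showed that unimodular lattices with automorphism group $\{\pm1\}$ carry almost all of the mass in large rank. Neither result restricts a lattice that is chosen for its density, and we know of no earlier subexponential bound for the automorphism group of a densest lattice.

The closest earlier technique comes from the study of extremal lattices. There one splits a lattice under a single automorphism of prime order, bounds the index of the sum of the two pieces, and applies Hermite's bound to each piece; see Nebe \cite{Neb}. We split under a whole abelian group $A$. The index is then governed by the ring generated by $A$, which we view as a second lattice. We show that if $\Lambda$ is dense, then this ring has no dense sublattice. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS} then bounds the number of its short vectors, and these include the elements of $A$. The passage to non-abelian groups uses work of Pyber \cite{Pyb} and Sabatini \cite{Sab}.

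Regarding lower bounds for kissing numbers, Laarhoven and Kominers \cite{LK} recently constructed lattices with at least $e^{2\sqrt n}$ shortest vectors. Related results were obtained from locally dense lattices in \cite{BHLS}, and Craig's lattices were studied in \cite{DNR}. Theorems~\ref{thm:orbit} and~\ref{thm:D} show that orbits and Schur-closed chains cannot exceed the size $e^{\sqrt n}$, apart from logarithmic factors in the exponent.

\section{Preliminaries}

\subsection{Notation}

A lattice is a discrete subgroup of a finite-dimensional real inner product space. Sublattices may have any rank, and all invariants of a lattice are computed in its real span.

\begin{center}
\begin{tabular}{|c|l|}\hline
\textit{Symbol} & \textit{Meaning}\\ \hline
$\rk\Lambda$, $\det\Lambda$ & Rank and covolume of $\Lambda$, with $\det\{0\}=1$\\
$\lambda(\Lambda)$ & Length of a shortest non-zero vector\\
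$\mu(\Lambda)$ & Covering radius\\
$\gamma(\Lambda)$ & Hermite invariant $\lambda(\Lambda)^2/(\det\Lambda)^{2/\rk\Lambda}$\\
$\Aut(\Lambda)$ & Group of linear isometries of $\Lambda$\\
$\Lambda/M$ & Projection of $\Lambda$ orthogonally to a primitive sublattice $M$\\
$\delta(\Lambda)$ & Minimum of $(\det M)^{1/\rk M}$ over non-zero sublattices $M$\\
$\theta(\Lambda)$ & Maximum of $(\det Q)^{1/\rk Q}$ over non-zero quotients $Q=\Lambda/M$\\ \hline
\end{tabular}
\end{center}

\subsection{Lattices and their canonical sublattices}

For a primitive sublattice $M$ we have $\det\Lambda=\det M\cdot\det(\Lambda/M)$. Minkowski's theorem gives
\begin{equation}\label{eq:mink}
\lambda(M)^2\le m\,(\det M)^{2/m}
\end{equation}
for every lattice $M$ of rank $m\ge1$. A lattice $\Lambda$ of rank $n$ is \emph{semistable} if $\delta(\Lambda)=(\det\Lambda)^{1/n}$, or equivalently, if $\theta(\Lambda)=(\det\Lambda)^{1/n}$. We use the canonical filtration of Stuhler \cite{Stu} and Grayson \cite{Gra} in the following form.

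\begin{lemma}\label{lem:canon}
Let $\Lambda$ be a non-zero lattice and let $s>0$. There is a primitive $\Aut(\Lambda)$-invariant sublattice $\Lambda_s$ with the following properties.
\begin{enumerate}
\item[(i)] If $\Lambda_s\neq0$, then $\theta(\Lambda_s)\le s$.
\item[(ii)] If $\Lambda_s\ne\Lambda$, then $\delta(\Lambda/\Lambda_s)\ge s$.
\item[(iii)] If $s=\delta(\Lambda)$, then $\Lambda_s\ne0$ and $\det\Lambda_s=s^{\rk\Lambda_s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many sublattices have covolume below a given bound, so the function $M\mapsto s^{-\rk M}\det M$ attains its minimum. The standard inequality
\[
\det(M\cap M')\det(M+M')\le\det M\,\det M'
\]
(see \cite{Gra}) shows that a sum of minimizers is a minimizer. Let $\Lambda_s$ be the largest minimizer. It is invariant, and it is primitive because passing to the primitive hull would otherwise decrease the covolume. Comparing $\Lambda_s$ with the sublattices that it contains gives (i), and comparing it with those that contain it gives (ii). If $s=\delta(\Lambda)$, then the minimum equals $1$ and is attained by a non-zero sublattice, which gives (iii).
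\end{proof}

\subsection{Short vectors and nilpotent subgroups}

We require two substantial results from the literature. The first is the reverse Minkowski theorem.

\begin{theorem}[\cite{RS}]\label{thm:RS}
Let $L$ be a lattice of rank $m$ with $\delta(L)\ge1$, and put $t=10(\log m+2)$. Then $\sum_{y\in L}e^{-\pi t^2\|y\|^2}\le 3/2$.
\end{theorem}

After rescaling, it follows that for every non-zero lattice $L$ of rank at most $n$ and every $T>0$,
\begin{equation}\label{eq:count}
\#\{y\in L:\ 0<\|y\|^2\le T\}\le\exp\big(C\ell^2\,T/\delta(L)^2\big).
\end{equation}

The second result relies on the classification of finite simple groups. It goes back to Pyber, and Sabatini proved that the subgroup may even be taken of class at most $2$.

\begin{theorem}[\cite{Pyb,Sab}]\label{thm:nilp}
Every finite group $G$ has a nilpotent subgroup $H$ such that
\[
\log|G|\le C\log|H|\cdot\log(2+\log|G|).
\]
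\end{theorem}

\subsection{An order associated with an abelian group of automorphisms}\label{ss:order}

Let $\Lambda$ be a lattice of rank $n\ge 1$ with real span $V$, and let $A\subseteq\Aut(\Lambda)$ be an abelian subgroup. Let $R\subseteq\End(\Lambda)$ be the $\Z$-span of $A$. The algebra $R\otimes\Q$ is a quotient of $\Q[A]$, so it is a product $K_1\times\dots\times K_h$ of cyclotomic fields. Write $e_i$ for the idempotent of $K_i$, and $d_i$ and $\Delta_i$ for the degree and discriminant of $K_i$. The image of $A$ in $K_i$ is generated by a root of unity $\zeta_i$. Thus $e_iR=\Z[\zeta_i]$ is the ring of integers $O_i$ of $K_i$.

The spaces $V_i=e_iV$ are pairwise orthogonal, because they involve disjoint sets of complex characters of $A$. Each $V_i$ has dimension $n_i=m_id_i$ for some integer $m_i\ge1$. In particular, $\rk R=\sum_i d_i\le n$. For $Y\subseteq\{1,\dots,h\}$, put $e_Y=\sum_{i\in Y}e_i$. Since $e_Y$ is a rational orthogonal projection, $e_Y\Lambda$ is a quotient lattice of $\Lambda$.

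\begin{lemma}\label{lem:disc}
For every $i$ we have $|\Delta_i|^{1/d_i}\ge d_i/(C\ell)$.
\end{lemma}

\begin{proof}
Let $f$ be the order of $\zeta_i$. Then $d_i\le f\le 2d_i^2\le2n^2$, and by \cite[Proposition 2.7]{Was},
\[
|\Delta_i|^{1/d_i}=f\prod_{p\mid f}p^{-1/(p-1)}.
\]
Put $y=2+\log f$. Mertens' estimate gives
\[
\sum_{p\mid f}\frac{\log p}{p-1}\le\sum_{p\le y}\frac{\log p}{p-1}+\frac{\log f}{y-1}\le\log y+C .
\]
Since $y\le C\ell$, the result follows.
\end{proof}

\section{Abelian groups of automorphisms}\label{sec:abelian}

We keep the notation of Section~\ref{ss:order}. In this section we turn $R$ into a lattice, bound the covolumes of its sublattices from below (Proposition~\ref{prop:key}), and deduce a bound for $|A|$ (Corollary~\ref{cor:abelian}).

\subsection{Admissible weights}

\begin{definition}
Positive real numbers $w_1,\dots,w_h$ are \emph{admissible weights} if
\begin{equation}\label{eq:adm}
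\det(e_Y\Lambda)^2\le\prod_{i\in Y}w_i^{\,n_i}\qquad\text{for all } Y\subseteq\{1,\dots,h\}.
\end{equation}
Their \emph{total} is $T=\sum_i n_iw_i$.
\end{definition}

\begin{lemma}\label{lem:weights}
There are admissible weights with total $n\,\theta(\Lambda)^2$. There are also admissible weights with total at most $2\pi e\,\mu(\Lambda)^2$.
\end{lemma}

\begin{proof}
For the first assertion, take $w_i=\theta(\Lambda)^2$ for all $i$.

For the second, we use the fact that Gaussians maximize entropy. Let $X$ be uniformly distributed in the Voronoi cell of $\Lambda$, and put
\[
\sigma_i^2=\frac{\mathbb{E}\|e_iX\|^2}{n_i},\qquad w_i=2\pi e\,\sigma_i^2 .
\]
The total is $2\pi e\,\mathbb{E}\|X\|^2\le2\pi e\,\mu(\Lambda)^2$.

Fix a non-empty set $Y$, and let $\varphi$ be the density of $e_YX$ on $e_YV$. The map $e_Y$ induces a surjective homomorphism of tori $V/\Lambda\to e_YV/e_Y\Lambda$, so $e_YX$ is uniformly distributed modulo $e_Y\Lambda$. Hence $\varphi\le1/\det(e_Y\Lambda)$ almost everywhere. Let $\psi$ be the density of the centered Gaussian on $e_YV$ whose covariance operator is $\sigma_i^2$ on $V_i$. By Jensen's inequality, $\mathbb{E}\log(\psi/\varphi)(e_YX)\le0$. Therefore
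\[
\log\det(e_Y\Lambda)\le-\mathbb{E}\log\varphi(e_YX)\le-\mathbb{E}\log\psi(e_YX)=\sum_{i\in Y}\frac{n_i}{2}\log w_i,
\]
which is \eqref{eq:adm}.
\end{proof}

Given admissible weights, we regard $R$ as a lattice by means of the positive definite form
\begin{equation}\label{eq:form}
\|x\|^2=\sum_{i=1}^h w_im_i\Tr_{K_i/\Q}(x_i\overline{x_i}),\qquad x_i=e_ix .
\end{equation}
Every $g\in A$ satisfies $\|g\|^2=T$, and multiplication by $g$ is an automorphism of the lattice $R$. For a non-zero ideal $\fa\subseteq O_i$, the covolume with respect to \eqref{eq:form} is given by
\begin{equation}\label{eq:ideal}
(\det\fa)^2=(w_im_i)^{d_i}\,|\Delta_i|\,\N(\fa)^2 .
\end{equation}

\subsection{Sublattices of the order}

\begin{proposition}\label{prop:key}
For all admissible weights, $\delta(R)^2\ge\lambda(\Lambda)^2/(C\ell)$.
\end{proposition}

\begin{proof}
Write $\delta=\delta(R)$ and $\lambda=\lambda(\Lambda)$. Let $J=R_\delta$ be the sublattice of Lemma~\ref{lem:canon}, so that $J\neq0$ and $\det J=\delta^{\rk J}$. Since $J$ is invariant under multiplication by $A$, it is an ideal of $R$. Hence $J\otimes\Q=\prod_{i\in Y}K_i$ for a non-empty set $Y$. We renumber the fields so that
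\[
Y=\{1,\dots,r\}\qquad\text{and}\qquad m_1\ge m_2\ge\dots\ge m_r,
\]
and we put $n_Y=n_1+\dots+n_r$. We filter $J$ and $e_Y\Lambda$ in opposite directions.

\smallskip
\textbf{Step 1: the filtration of $J$.} For $1\le i\le r+1$, let
\[
J_i=\{x\in J:\ e_jx=0\text{ for all }j<i\}.
\]
For $i\le r$, the image $\fa_i=e_iJ_i$ is a non-zero ideal of $O_i$, and it is the quotient lattice $J_i/J_{i+1}$. By the definition of $\delta$ we have $\det J_{i+1}\ge\delta^{\rk J_{i+1}}$, so
\[
\prod_{j\le i}\det\fa_j=\frac{\det J}{\det J_{i+1}}\le\delta^{\,d_1+\dots+d_i}\qquad(1\le i\le r).
\]
Raise the $i$-th inequality to the power $m_i-m_{i+1}\ge0$ for $i<r$, and the last one to the power $m_r$. Multiplying the results gives $\prod_{i\le r}(\det\fa_i)^{m_i}\le\delta^{n_Y}$. By \eqref{eq:ideal}, this means that
\begin{equation}\label{eq:upper}
\prod_{i\le r}\big(w_im_i|\Delta_i|^{1/d_i}\big)^{n_i}\N(\fa_i)^{2m_i}\le\delta^{2n_Y}.
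\end{equation}

\textbf{Step 2: the filtration of $e_Y\Lambda$.} For $0\le i\le r$, let
\[
M_i=\{v\in e_Y\Lambda:\ e_jv=0\text{ for all }j>i\}.
\]
For $i\ge1$, the image $P_i=e_iM_i$ is a full lattice in $V_i$, and it is the quotient $M_i/M_{i-1}$. By \eqref{eq:adm},
\begin{equation}\label{eq:P}
\prod_{i\le r}(\det P_i)^2=\det(e_Y\Lambda)^2\le\prod_{i\le r}w_i^{n_i}.
\end{equation}
Moreover, $P_i$ is a projective $O_i$-module of rank $m_i$, so $\fa_iP_i$ has index $\N(\fa_i)^{m_i}$ in $P_i$.

\smallskip
\textbf{Step 3: sublattices of $\Lambda$.} We claim that $\fa_iP_i\subseteq\Lambda$. Let $x\in J_i$ and $v\in M_i$, and write $v=e_Yu$ with $u\in\Lambda$. The element $x$ has non-zero components only at the indices $i,\dots,r$, and $v$ only at the indices $1,\dots,i$. Thus
\[
(e_ix)(e_iv)=xv=xu\in\Lambda,
\]
which proves the claim. Applying \eqref{eq:mink} to the lattice $\fa_iP_i$, which has rank $n_i$, we obtain
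\[
(\lambda^2/n_i)^{n_i}\le\N(\fa_i)^{2m_i}(\det P_i)^2 .
\]
We multiply over $i$ and use \eqref{eq:P} to get
\begin{equation}\label{eq:lower}
\prod_{i\le r}(\lambda^2/n_i)^{n_i}\le\prod_{i\le r}w_i^{n_i}\N(\fa_i)^{2m_i}.
\end{equation}
Since $n_i=m_id_i$, combining \eqref{eq:upper} and \eqref{eq:lower} yields
\[
\delta^{2n_Y}\ge\prod_{i\le r}\left(\frac{\lambda^2\,|\Delta_i|^{1/d_i}}{d_i}\right)^{n_i}.
\]
The result now follows from Lemma~\ref{lem:disc}.
\end{proof}

\begin{definition}
For a lattice $\Lambda$ of rank $n\ge1$, let
\[
\kappa(\Lambda)=\frac{\min\{\mu(\Lambda)^2,\ n\,\theta(\Lambda)^2\}}{\lambda(\Lambda)^2}.
\]
\end{definition}

\begin{corollary}\label{cor:abelian}
Every abelian subgroup $A\subseteq\Aut(\Lambda)$ satisfies $\log|A|\le C\kappa(\Lambda)\,\ell^3$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:weights}, there are admissible weights with total $T\le2\pi e\,\kappa(\Lambda)\lambda(\Lambda)^2$. The elements of $A$ are distinct vectors of $R$ of squared length $T$. By \eqref{eq:count} and Proposition~\ref{prop:key},
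\[
\log|A|\le C\ell^2\,T/\delta(R)^2\le C\kappa(\Lambda)\,\ell^3. \qedhere
\]
\end{proof}

\section{Automorphism groups of dense lattices}

\subsection{From abelian subgroups to the full group}

\begin{lemma}\label{lem:group}
Every finite subgroup $G\subseteq\GL_n(\Z)$ has an abelian subgroup $A$ with
$\log|G|\le C\ell^2\log|A|$.
\end{lemma}

\begin{proof}
Reduction modulo $3$ is injective on $G$, so $|G|\le3^{n^2}$. By Theorem~\ref{thm:nilp}, there is a nilpotent subgroup $H$ with $\log|G|\le C\ell\log|H|$. Let $A$ be maximal among the abelian normal subgroups of $H$. Since $H$ is nilpotent, $A$ is its own centralizer in $H$.

Let $S$ be the set of characters of $A$ that occur in $\C^n$. Then $|S|\le n$, and $H$ permutes $S$. As $A$ acts faithfully, $S$ generates the character group of $A$. A minimal generating subset $S'\subseteq S$ has at most $\log_2|A|$ elements. An element of $H$ that fixes every character in $S'$ centralizes $A$, and hence lies in $A$. It follows that $[H:A]\le n^{\log_2|A|}$. Thus $\log|H|\le\log_2(2n)\log|A|$, which proves the lemma.
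\end{proof}

\begin{theorem}\label{thm:main}
Every lattice $\Lambda$ of rank $n\ge1$ satisfies
\[
\log|\Aut(\Lambda)|\le C\,\frac{\min\{\mu(\Lambda)^2,\ n\,\theta(\Lambda)^2\}}{\lambda(\Lambda)^2}\,(\log 2n)^5 .
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:group} to $G=\Aut(\Lambda)$, and then apply Corollary~\ref{cor:abelian} to the resulting abelian subgroup.
\end{proof}

\subsection{Consequences for lattice packings}

The following lemma is due to Rogers \cite{Rog}. We include its short proof.

\begin{lemma}\label{lem:rogers}
If $\Lambda$ has maximal packing density among lattices of its rank, then $\mu(\Lambda)\le\frac32\lambda(\Lambda)$.
\end{lemma}

\begin{proof}
Write $\mu=\mu(\Lambda)$. Every point of the ambient space is within distance $\mu/3$ of $\frac13\Lambda$. Applying this to a deep hole, we find $y\in\frac13\Lambda$ at distance at least $2\mu/3$ from $\Lambda$. The lattice $\Lambda+\Z y$ is the union of $\Lambda$ and the two cosets $\Lambda\pm y$. If $2\mu/3\ge\lambda(\Lambda)$, then it has the same minimum as $\Lambda$ and three times the density, which is impossible.
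\end{proof}

\begin{corollary}\label{cor:densest}
Every densest lattice packing in dimension $n$ has at most $\exp(C\ell^5)$ automorphisms.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with Lemma~\ref{lem:rogers}.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $m$ divide $n$, and let $\Lambda$ be the orthogonal sum of $m$ copies of a densest lattice of rank $n/m$. Then $\mu(\Lambda)^2/\lambda(\Lambda)^2\le9m/4$ by Lemma~\ref{lem:rogers}, while $|\Aut(\Lambda)|\ge2^mm!$. So the linear dependence on $\mu^2/\lambda^2$ in Theorem~\ref{thm:main} cannot be improved. The case $m=n$ shows that at least one logarithmic factor is needed.
\end{remark}

\begin{corollary}\label{cor:semistable}
If $\Lambda$ is semistable, then $\gamma(\Lambda)\log|\Aut(\Lambda)|\le Cn\ell^5$. This applies in particular if $\Lambda$ is an integral unimodular lattice, or if $\Aut(\Lambda)$ acts irreducibly on $\Lambda\otimes\Q$.
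\end{corollary}

\begin{proof}
For semistable $\Lambda$ we have $n\,\theta(\Lambda)^2/\lambda(\Lambda)^2=n/\gamma(\Lambda)$, so Theorem~\ref{thm:main} applies. A unimodular lattice is semistable because all its sublattices have integral Gram matrices. In the irreducible case, the sublattice of Lemma~\ref{lem:canon}(iii) must equal $\Lambda$.
\end{proof}

A family of lattices has packing density $2^{-O(n)}$ precisely when $\gamma\ge\alpha n$ for some fixed $\alpha>0$. This condition says little about an orthogonal summand of small rank, so the natural statement allows a small part to be discarded.

\begin{corollary}\label{cor:good}
Let $0<\alpha,\varepsilon<1$, and suppose that $\gamma(\Lambda)\ge\alpha n$. Then $\Lambda$ has a primitive $\Aut(\Lambda)$-invariant sublattice $\Lambda'$ of rank at least $(1-\varepsilon)n$ such that
\[
\log|\Aut(\Lambda')|\le C\alpha^{-1-1/\varepsilon}\,\ell^5 .
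\]
\end{corollary}

\begin{proof}
Scale $\Lambda$ so that $\det\Lambda=1$; then $\lambda(\Lambda)^2\ge\alpha n$. Let $\Lambda'=\Lambda_s$ with $s=\alpha^{-1/(2\varepsilon)}$, and let $n'$ be its rank. By \eqref{eq:mink} and Lemma~\ref{lem:canon}(ii),
\[
1=\det\Lambda'\cdot\det(\Lambda/\Lambda')\ge\alpha^{n/2}s^{\,n-n'}.
\]
Hence $n-n'\le\varepsilon n$. By Lemma~\ref{lem:canon}(i) we have $\kappa(\Lambda')\le s^2/\alpha$, and Theorem~\ref{thm:main} gives the result.
\end{proof}

\section{Orbits of short vectors}

We now allow $\Lambda$ to be arbitrary. Lemma~\ref{lem:canon} separates it into a dense sublattice, which has few automorphisms, and a sparse quotient, which has few short vectors.

\begin{theorem}\label{thm:orbit}
Let $\Lambda$ be a lattice of rank at most $n$, and let $v\in\Lambda$ be non-zero. Then
\[
\log|\Aut(\Lambda)\,v|\le C\,\frac{\|v\|}{\lambda(\Lambda)}\,\sqrt n\,\ell^{7/2}.
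\]
\end{theorem}

\begin{proof}
Write $G=\Aut(\Lambda)$ and $\lambda=\lambda(\Lambda)$, and let $s>0$. Decompose $v=v'+v''$, where $v'$ lies in the real span of $\Lambda_s$ and $v''\in\Lambda/\Lambda_s$ is orthogonal to it. Then $|Gv|\le|Gv'|\,|Gv''|$.

The group $G$ acts on the span of $\Lambda_s$ through $\Aut(\Lambda_s)$. If $\Lambda_s\ne0$, then $\lambda(\Lambda_s)\ge\lambda$ and $\theta(\Lambda_s)\le s$. So Theorem~\ref{thm:main} gives
\[
\log|Gv'|\le C\,ns^2\ell^5/\lambda^2 .
\]
If $v''\neq0$, then $Gv''$ consists of non-zero vectors of $\Lambda/\Lambda_s$ of length at most $\|v\|$, and $\delta(\Lambda/\Lambda_s)\ge s$. So \eqref{eq:count} gives
\[
\log|Gv''|\le C\,\ell^2\|v\|^2/s^2 .
\]
Both bounds are trivial in the excluded cases. The theorem follows on choosing
$s^2=\lambda\|v\|\,n^{-1/2}\ell^{-3/2}$.
\end{proof}

\begin{corollary}
If the shortest vectors of a lattice of rank $n$ form $k$ orbits under its automorphism group, then its kissing number is at most $k\exp(C\sqrt n\,\ell^{7/2})$. \qed
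\end{corollary}

\section{Kissing numbers of lattices from binary codes}

For $c\in\F_2^n$, let $\bar c\in\{0,1\}^n\subset\Z^n$ denote its lift. We write $*$ for the coordinatewise, or Schur, product on $\F_2^n$ and on $\R^n$. The group $\F_2^n$ acts on $\R^n$ by the sign changes
\[
\sigma_c(x)=x-2\,\bar c*x .
\]
The lattices in this section are invariant under many sign changes, which allows us to apply Theorem~\ref{thm:orbit}.

\subsection{Lattices containing the lifts of a code}

\begin{lemma}\label{lem:code}
Let $\cC\subseteq\F_2^n$ be a linear code. Let $M\subseteq\Z^n$ be a non-zero lattice that is invariant under $\sigma_c$ for all $c\in\cC$, and whose reduction modulo $2$ lies in $\cC$. For $B\ge1$, the vectors of $M$ of length at most $B\lambda(M)$ reduce to at most $\exp(CB\sqrt n\,\ell^{9/2})$ distinct codewords.
\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_n$ be the coordinate functionals on $\cC$. Let $x\in M$ have length at most $B\lambda(M)$, and let $c$ be its reduction. Choose $I\subseteq\supp(c)$ such that $(\xi_j)_{j\in I}$ is a basis of the span of $(\xi_j)_{j\in\supp(c)}$.

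The code $\cC$ projects onto $\F_2^I$, and $x_j\ne0$ for $j\in I$. Hence the orbit of $x$ under the sign changes has at least $2^{|I|}$ elements. By Theorem~\ref{thm:orbit}, we have $|I|\le b$, where $b=CB\sqrt n\,\ell^{7/2}$.

The set $I$ determines $c$. Indeed, if $\xi_k$ lies in the span of $(\xi_j)_{j\in I}$, then $c_k$ is determined by the conditions $c_j=1$ for $j\in I$. Otherwise $c_k=0$. There are at most $(n+1)^b$ subsets of size at most $b$, which proves the result.
\end{proof}

\begin{theorem}\label{thm:lifts}
Let $\cC\subseteq\F_2^n$ be a non-zero linear code, and let $\Lambda\subset\R^n$ be any lattice that contains $\bar c$ for every $c\in\cC$. For $B\ge1$, the code $\cC$ has at most $\exp(CB\sqrt n\,\ell^{9/2})$ words of weight at most $B^2\lambda(\Lambda)^2$. In particular, if $\cC$ has at least $e^{\beta n}$ words of minimum weight, where $\beta>0$, then $\lambda(\Lambda)\le C\ell^{9/2}/\beta$.
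\end{theorem}

\begin{proof}
Let $M\subseteq\Lambda$ be the $\Z$-span of the lifts, so that $\lambda(M)\ge\lambda(\Lambda)$. The identity
\[
\sigma_c(\overline{c'})=\overline{c+c'}-\bar c
\]
shows that $M$ satisfies the hypotheses of Lemma~\ref{lem:code}. Since $\|\bar c\|^2$ is the weight of $c$, the first assertion follows. For the second, let $d\le n$ be the minimum weight and take $B=\sqrt d/\lambda(\Lambda)\ge1$.
\end{proof}

\subsection{Construction D with Schur-closed chains}

Let $\cC_0\subseteq\cC_1\subseteq\dots\subseteq\cC_a=\F_2^n$ be linear codes. The chain is \emph{Schur-closed} if $c*c'\in\cC_{i+1}$ whenever $c,c'\in\cC_i$ and $i<a$. By Kositwattanarerk and Oggier \cite{KO}, the set
\begin{equation}\label{eq:D}
\Lambda=\Big\{\sum_{i=0}^{a-1}2^i\,\overline{c_i}+2^az\ :\ c_i\in\cC_i,\ z\in\Z^n\Big\}
\end{equation}
is a lattice if and only if the chain is Schur-closed, and it is then the Construction~D lattice of the chain. The next theorem counts all of its shortest vectors, whether or not they are lifts of codewords.

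\begin{theorem}\label{thm:D}
For every Schur-closed chain, the lattice \eqref{eq:D} has kissing number at most $\exp(C\sqrt n\,\ell^{11/2})$.
\end{theorem}

\begin{proof}
After removing zero codes from the chain and rescaling, we may assume that $\cC_0\ne0$. Then $\lambda=\lambda(\Lambda)\le\sqrt n$. Put $\cC_i=\F_2^n$ for $i>a$. For $i\ge0$, let
\[
M_i=2^{-i}(\Lambda\cap2^i\Z^n),
\]
so that $\lambda(M_i)\ge2^{-i}\lambda$. By the uniqueness of binary expansions, $M_i$ is the lattice \eqref{eq:D} of the chain $\cC_i\subseteq\dots\subseteq\cC_a$ when $i\le a$, and $M_i=\Z^n$ when $i\ge a$. In particular, $M_i$ reduces to $\cC_i$ modulo~$2$.

We check that $M_i$ is invariant under $\sigma_c$ for $c\in\cC_i$. This is clear for $i\ge a$. For $i<a$ and $x=\sum_{j=i}^{a-1}2^{j}\,\overline{c_j}+2^az\in 2^iM_i$, we have
\[
2\,\bar c*x=\sum_{j=i}^{a-1}2^{j+1}\,\overline{c*c_j}+2^{a+1}\,\bar c*z .
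\]
This lies in $2^iM_i$ because $c*c_j\in\cC_{j+1}$. So Lemma~\ref{lem:code} applies to each $M_i$.

Let $x$ and $y$ be shortest vectors of $\Lambda$ with $y\equiv x\pmod{2^i}$. Then $2^{-i}(y-x)$ lies in $M_i$ and has length at most $2\lambda(M_i)$. For fixed $x$, its reduction modulo $2$ determines $y$ modulo $2^{i+1}$. By Lemma~\ref{lem:code} with $B=2$, the shortest vectors in one class modulo $2^i$ therefore occupy at most $\exp(C\sqrt n\,\ell^{9/2})$ classes modulo $2^{i+1}$.

Finally, the coordinates of a shortest vector have absolute value at most $\sqrt n$. Such a vector is therefore determined by its class modulo $2^k$ as soon as $2^k>2\sqrt n$. We may take $k\le C\ell$, and multiplying the bounds for $i=0,\dots,k-1$ proves the theorem.
\end{proof}

\section{Conclusion and future research}

Theorem~\ref{thm:main} determines, up to a power of $\log n$ in the exponent, how many automorphisms a lattice can have in terms of the ratio of its covering radius to its minimum. Several questions remain. We have not tried to optimize the exponent $5$, and the examples in Remark~\ref{rem:sharp} would permit the exponent $1$. That would give a polynomial bound for the automorphism groups of densest lattices. We also do not know whether Theorem~\ref{thm:orbit} is close to optimal for shortest vectors, since the orbits in the Barnes--Wall lattices are only of quasi-polynomial size. Finally, our results leave open the existence of lattices with exponential kissing number. They show that such a lattice would have exponentially many orbits of shortest vectors, and that it could not arise from a Schur-closed chain of binary codes.

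\end{document}
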